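\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{maintheorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{ddef}[prop]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title{On the local topology of nodal sets of analytic elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35B05, 31B05, 58K15, 14P25, 58J50}
\keywords{Nodal set, harmonic polynomial, elliptic equation, topological equivalence, non-isolated singularity}

\begin{abstract}
We prove that, near each of its zeros, a solution of a second order linear elliptic equation with analytic coefficients in three variables is topologically equivalent to a harmonic polynomial. We also determine all topological types that occur, and find that they do not depend on the equation. In higher dimension the same models describe the nodal set outside a subset of codimension four.
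\end{abstract}

\maketitle

\section{Introduction}

Let $u\not\equiv 0$ be a germ at $0\in\R^n$ of a real solution of
\begin{equation}\label{eq-L}
Lu=\sum_{i,j}a_{ij}\,\partial_i\partial_j u+\sum_i b_i\,\partial_i u+cu=0 ,
\end{equation}
with $u(0)=0$. Throughout the article the coefficients are real analytic and the matrix $(a_{ij})$ is symmetric and positive definite, so that $u$ is analytic. Laplace eigenfunctions of analytic Riemannian manifolds are the main example. We are concerned with the shape of the \emph{nodal set} $\{u=0\}$.

In suitable linear coordinates the \emph{leading form} of $u$, that is, the lowest homogeneous part of its Taylor series, is a harmonic polynomial. L.~Bers proved this under much weaker regularity assumptions \cite{Bers}. In \cite{Cheng}, S.-Y.~Cheng asserted that an eigenfunction is carried to its leading form by a $C^1$ change of coordinates. This is correct when the leading form has an isolated critical point, and hence for $n=2$. For $n\geq3$ the argument has a gap, noticed by Y.~Colin de Verdi\`ere (see \cite[App.~E]{BM}), and the nodal set need not even be homeomorphic to the zero set of the leading form. Much has since been learned about the size and regularity of nodal sets and nodal domains, see for instance \cite{HS,Bar,LM,BET}. Far less is known about their topology near singular points, as C.~B\"ar points out in \cite[\S1]{Bar}.

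What may survive of Cheng's assertion is that \emph{some} harmonic polynomial is a local model. Two germs $f,g$ are \emph{topologically equivalent} if $g=f\circ\Psi$ for a germ of homeomorphism $\Psi$ of $(\R^n,0)$. Extending a theorem of T.~Mostowski \cite{Mos}, M.~Bilski, A.~Parusi\'nski and G.~Rond showed that every analytic germ is topologically equivalent to a polynomial \cite{BPR}, but their approximation does not respect differential equations. If $u$ is harmonic and has an isolated critical point, a long Taylor polynomial of $u$ is a harmonic model \cite{Kuo}. If the nodal set is singular along curves, however, truncation will in general destroy them, and to our knowledge the question was open even for $L=\Delta$. Our first result answers it in dimension three.

\begin{maintheorem}\label{theo-main}
Let $u$ be a germ of solution of \eqref{eq-L} at $(\R^3,0)$, with $u(0)=0$. Then $u$ is topologically equivalent to a harmonic polynomial.
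\end{maintheorem}

We obtain it from a complete list of the possible singularities. The nodal set cuts a small sphere around the origin along a graph with vertices of even valence, whose faces are coloured by the sign of $u$. This \emph{even graph} (Definition \ref{def-graph}) is the \emph{link} of $u$. It determines $u$ up to topological equivalence (Proposition \ref{prop-link}).

\begin{maintheorem}\label{theo-links}
Fix an operator $L$ as in \eqref{eq-L} at $(\R^3,0)$. An even graph is equivalent to the link of a solution of $Lu=0$ if and only if, for every $k\geq2$, it has an even number of vertices of valence $2k$. For $L=\Delta$ the solution can be taken to be a polynomial.
\end{maintheorem}

In particular, all these equations have the same nodal singularities. The harmonic polynomial in Theorem \ref{theo-main} usually vanishes to a much higher order than $u$, and it cannot always be taken homogeneous. Indeed, three circles bounding disjoint discs form a link by Theorem \ref{theo-links}. A homogeneous model would cut the sphere in the same pattern. The antipodal map would then preserve one of the three discs, contradicting Brouwer's fixed point theorem.

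Here is an outline of the construction behind Theorem \ref{theo-links}. We first show that the given graph results from a highly symmetric graph $G$ by smoothing some double points, the remaining vertices being on one great circle. Next, $G$ is realized by a weighted homogeneous polynomial, built from a real polynomial in one variable. The singular curves that must be kept now lie in a plane, so that keeping them becomes a divisibility condition on the Cauchy data along this plane. This condition has polynomial solutions with many free parameters. We use these parameters to smooth each double point in the required way, and check that the resulting deformation is trivial everywhere else.

Two of these steps build on earlier work on spherical harmonics. The controlled smoothing of double points is the method of A.~Stern and H.~Lewy, see \cite{Lewy}. The idea of cutting the sphere along a symmetric curve, and of realizing the resulting forest by a polynomial through uniformization, is due to A.~Eremenko, D.~Jakobson and N.~Nadirashvili \cite{EJN}. They classified the non-singular nodal sets of spherical harmonics on $S^2$ and announced an extension to singular ones \cite[Rem.~1.4]{EJN}. Their results concern homogeneous harmonic polynomials, whose links are antipodally symmetric.

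Section \ref{sec-links} reduces the problem to links, and the two theorems are proved in Section \ref{sec-proof}. In Section \ref{sec-higher} we deduce that, in any dimension, nodal sets have harmonic polynomial models outside a set of codimension four. We do not know whether such models exist at the remaining points. We also show that, for every $n\geq3$, there are analytic functions without local extrema that are not topologically equivalent to any solution of an equation \eqref{eq-L}.

\section{Even graphs, ordinary germs}\label{sec-links}

\begin{ddef}\label{def-graph}
An \emph{even graph} is a non-empty compact subset $\Gamma$ of a $2$-sphere, together with a colouring of the components of its complement in black and white, with the following property. Each $p\in\Gamma$ has a topological chart $\zeta\in\C$, centred at $p$, in which $\Gamma$ is $\{\re\zeta^k=0\}$ and the black set is $\{\re\zeta^k>0\}$, for some $k\geq1$. The points with $k\geq2$ are the \emph{vertices}, of \emph{order} $k$ and valence $2k$. The components of the rest of $\Gamma$ are the \emph{edges}, and may be circles. The graph is \emph{balanced} if it has an even number of vertices of each order.
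\end{ddef}

Two even graphs are \emph{equivalent} if a homeomorphism of the spheres maps one onto the other and preserves the colours. At a vertex of order two, the \emph{positive smoothing} replaces the local picture of $x_1x_2$ by that of $x_1x_2+\gamma$ with $\gamma>0$ small. It joins the two black sectors. The \emph{negative smoothing}, with $\gamma<0$, separates them. We use freely the classical fact that the topological, piecewise linear and smooth classifications of surfaces, and of graphs in them, agree (see \cite{Moise}).

A smooth function $\varphi$ on a surface has an \emph{ordinary zero of order $k$} at $p$ if its leading form at $p$ is a product of $k$ pairwise non-proportional real linear forms. In polar coordinates around $p$ we then have $\varphi=s^k\widetilde\varphi(s,\theta)$, where $\widetilde\varphi$ is smooth up to $s=0$ and $\widetilde\varphi(0,\cdot)$ has $2k$ zeros, all simple. Straightening the $2k$ arcs $\widetilde\varphi=0$, we get $\varphi=s^kb\cos k\theta$ with $b$ smooth and positive. Replacing $s$ by $sb^{1/k}$, we arrive at
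\begin{equation}\label{eq-normal}
\varphi=\re\zeta^k
\end{equation}
in a topological chart $\zeta$ that is a smooth chart away from $p$.

\begin{ddef}
An analytic germ $f\colon(\R^3,0)\to(\R,0)$ is \emph{ordinary} if
\begin{enumerate}
\item it takes both signs in every neighbourhood of $0$;
\item the set $\Sigma=\{f=0,\ \dd f=0\}$ has dimension at most one;
\item at each point of $\Sigma\setminus\{0\}$ near $0$, the leading form of $f$ is a product of pairwise non-proportional real linear forms.
\end{enumerate}
\end{ddef}

Suppose that an analytic function has constant order $k\geq1$ along a submanifold $T$. Its derivatives of order $k-1$ vanish on $T$. Differentiating them along $T$, we see that its leading form at $p\in T$ is invariant under translations by $T_pT$. For an ordinary germ, $\Sigma\setminus\{0\}$ consists of finitely many smooth half-branches, along each of which the order is constant. Hence the restriction of $f$ to a surface transverse to a half-branch has an ordinary zero, of the same order as $f$.

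\begin{lem}\label{lem-leading}
Let $u$ be a solution of \eqref{eq-L} in $n$ variables, of constant order $k\geq1$ along a submanifold $T$. Its leading form at $p\in T$ is the pull-back of a form $H$ on $\R^n/T_pT$ that is harmonic in suitable linear coordinates. If $T$ has codimension one, then $k=1$. If $T$ has codimension two, then $H$ is a product of $k$ pairwise non-proportional real linear forms. In particular, for $n=3$, every germ of solution $u\not\equiv0$ with $u(0)=0$ is ordinary.
\end{lem}

\begin{proof}
Choose linear coordinates with $a_{ij}(p)=\delta_{ij}$. The lowest order terms of $Lu=0$ show that the leading form is harmonic. Being invariant under $T_pT$, it is a harmonic form on the orthogonal complement of $T_pT$. In one variable such a form is linear, and in two variables it is $\re(\lambda\zeta^k)$ with $\lambda\neq0$. For the last assertion, apply this to a stratification of the nodal set on whose strata the order is constant, and recall that a harmonic form of positive degree takes both signs.
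\end{proof}

We call \emph{radius} an analytic germ $\varrho\geq0$ at $(\R^3,0)$ that vanishes exactly at $0$. The next statement is a conic structure theorem for the function itself. Its proof follows Milnor's method \cite{Milnor}.

\begin{prop}\label{prop-cone}
Let $f$ be an ordinary germ and $\varrho$ a radius. For small $\varepsilon>0$, the set $S_\varepsilon=\{\varrho=\varepsilon\}$ is a sphere and $\varphi=f|_{S_\varepsilon}$ has only ordinary zeros. There is a homeomorphism $\Phi$ from the cone $([0,1]\times S_\varepsilon)/(\{0\}\times S_\varepsilon)$ onto $\{\varrho\leq\varepsilon\}$, sending the apex to $0$, such that
\[ f(\Phi(r,p))=r\,\varphi(p). \]
The zero set of $\varphi$, with $\{\varphi>0\}$ coloured black, is an even graph. Up to equivalence it depends neither on $\varepsilon$ nor on $\varrho$.
\end{prop}

This graph is the \emph{link} of $f$.

\begin{proof}
Let $\varrho_0,\varrho_1$ be two radii and put $Z=\{f=0\}$. Divide a small punctured neighbourhood $U$ of $0$ into the three manifolds $U\setminus Z$, $U\cap Z\setminus\Sigma$ and $U\cap\Sigma$. We claim that at each point of each of them there is a tangent vector on which $\dd\varrho_0$ and $\dd\varrho_1$ are positive, and so is $\dd(f^2)$ in the case of $U\setminus Z$. At a point where this fails, a convex combination of these differentials vanishes on the tangent space. Such points form a subanalytic set. If they accumulated at $0$, the curve selection lemma would give an analytic arc of them, issuing from $0$ and contained in one of the three manifolds. Along this arc the functions in question are positive and tend to $0$. They therefore have positive derivatives near $0$, which is a contradiction. This proves the claim, for $U$ small enough. In particular the small level sets of $\varrho_i$ are smooth and transverse to $Z\setminus\Sigma$ and $\Sigma$, so $f$ has only ordinary zeros on them.

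Let $X\to U$ be the oriented blow-up of $\Sigma$, which replaces each point of $\Sigma$ by its circle of normal directions. We construct a smooth vector field $\xi$ on $X$, tangent to $\partial X$, such that
\begin{equation}\label{eq-field}
\xi f=f,\qquad \xi\varrho_0>0,\qquad \xi\varrho_1>0,\qquad\text{and}\qquad \xi\varrho_0=\varrho_0\ \text{ over } Z.
\end{equation}
These conditions are convex, so it is enough to work locally. Away from $Z$, we extend and rescale the vector given by the claim. Near a point $q\in X$ over $Z$, we look for fields $\eta,\nu$ tangent to $\partial X$ with
\[ \eta f=f,\qquad \nu f=0,\qquad \eta\varrho_i(q)=0,\qquad \nu\varrho_i(q)>0\quad(i=0,1). \]
Then $\xi=\eta+\frac{\varrho_0-\eta\varrho_0}{\nu\varrho_0}\,\nu$ satisfies \eqref{eq-field} near $q$.

If $q\in Z\setminus\Sigma$, use $f$ as one of the coordinates, take $\eta=f\partial_f$, and let $\nu$ be the constant field given by the claim. If $q\in\partial X$, take cylindrical coordinates $(s,\theta,\tau)$ around $\Sigma$, with $\tau$ increasing away from the origin. Then $f=s^k\widetilde f$, where $\widetilde f$ is smooth and $\widetilde f(0,\cdot,\tau)$ has only simple zeros. We set
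\begin{align*}
\eta&=\frac{\widetilde f}{k\widetilde f+s\partial_s\widetilde f}\;s\partial_s, &
\nu&=\partial_\tau-\frac{\partial_\tau\widetilde f}{\widetilde f}\,\eta &&\text{if }\widetilde f(q)\neq0,\\
\eta&=\frac{\widetilde f}{\partial_\theta\widetilde f}\;\partial_\theta, &
\nu&=\partial_\tau-\frac{\partial_\tau\widetilde f}{\partial_\theta\widetilde f}\,\partial_\theta &&\text{if }\widetilde f(q)=0 .
\end{align*}
These fields have the required properties, because $s\partial_s\varrho_i$ and $\partial_\theta\varrho_i$ vanish on $\partial X$.

Since $\varrho_0$ is a coordinate on each half-branch of $\Sigma$ and $\xi\varrho_0=\varrho_0$ on $\partial X$, the flow of $\xi$ maps fibres of $X\to U$ to fibres. It thus descends to a continuous flow on $U$, which preserves $Z$ and the sign of $f$. A backward trajectory does not reach $0$ in finite time, because $f$ (outside $Z$) or $\varrho_0$ (on $Z$) decays exactly exponentially. On the other hand, $\xi\varrho_i$ has a positive lower bound over every shell $\{\varepsilon'\leq\varrho_i\leq\varepsilon\}$, so trajectories cross such a shell in bounded time. Hence we may define $\Phi(r,p)$ as the image of $p$ under the flow at time $\log r$.

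Each trajectory meets each small level set of $\varrho_0$ and of $\varrho_1$ exactly once. So the flow gives homeomorphisms between all these level sets, preserving the sign of $f$. They are spheres, as we see by taking for $\varrho_0$ the squared Euclidean norm. Finally, $\varphi$ takes both signs because $f$ does. Its zero set is therefore non-empty, and it is an even graph by \eqref{eq-normal}.
\end{proof}

\begin{prop}\label{prop-link}
The link of an ordinary germ is balanced. Two ordinary germs with equivalent links are topologically equivalent.
\end{prop}

\begin{proof}
For $k\geq2$, the points where $f$ has order at least $k$ form an analytic set of dimension at most one. Its half-branches at $0$ correspond to the vertices of order at least $k$ of the link. A germ of real analytic curve has an even number of half-branches, since each branch has an injective Puiseux parametrization by an interval around $0$. This gives the first assertion.

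For the second one, let $\varphi$ and $\psi$ be the restrictions of the two germs to small spheres. An equivalence $h$ between their zero sets can be chosen to be a diffeomorphism away from the vertices, and a symmetry of $\re\zeta^k$ in the charts \eqref{eq-normal} near each vertex. Then $\psi\circ h=b\,\varphi$, where $b=1$ near the vertices. Elsewhere $b$ is smooth and positive, since both functions have the same signs and vanish simply on the same curves. The map $(r,p)\mapsto(r/b(p),h(p))$ is a homeomorphism between neighbourhoods of the apexes of the cones, and it pulls $r\psi$ back to $r\varphi$. We conclude by Proposition \ref{prop-cone}.
\end{proof}

\section{Proof of Theorems \ref{theo-main} and \ref{theo-links}}\label{sec-proof}

By Lemma \ref{lem-leading} and Proposition \ref{prop-link}, the condition in Theorem \ref{theo-links} is necessary. We now fix an operator $L$ and a balanced even graph $\Gamma$, and construct a solution with link $\Gamma$.

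Denote the coordinates of $\R^3$ by $(x,y,t)$ and put $z=x+iy$. Links do not depend on the radius, so after a linear change of coordinates we may suppose that $a_{ij}(0)=\delta_{ij}$. Let $\mathcal G$ be the group of order four generated by the antipodal map and by the reflection $\sigma(x,y,t)=(x,-y,t)$. On the unit sphere $S^2$, the points with non-trivial stabilizer are those of the circle $M=\{y=0\}$ and the two points $\pm e$, where $e=(0,1,0)$.

The first step is to find $\Gamma$ among the smoothings of a symmetric graph.

\begin{prop}\label{prop-symmetric}
There are a polygonal even graph $G\subset S^2\setminus\{\pm e\}$, invariant under $\mathcal G$ together with its colouring, and a set $V=-V\subset M$ of vertices of $G$, with the following property. The vertices outside $V$ have order two, and smoothing all of them, with suitable signs, gives a graph equivalent to $\Gamma$.
\end{prop}

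The signs are not required to have any symmetry.

\begin{proof}
Group the vertices of $\Gamma$ in pairs of equal order. This is the only place where we use that $\Gamma$ is balanced. By a homeomorphism of the sphere, move each pair to a pair of antipodal points of $M$, and call $V$ the set of these points. We can also arrange that, in small disjoint round discs $D_v$ of equal size centred at the points $v\in V$, the black set is a union of circular sectors, and that the collection of all these sectors is $\mathcal G$-invariant.

Let $F$ be the complement of the interiors of the discs $D_v$, and let $A$ be the part in $F$ of the closure of the black set. It is a compact surface, each of whose components has boundary, and it meets $\partial F$ in one arc for each black sector. Such a surface is made of discs and bands. Thus $A$ is a regular neighbourhood in $F$ of a non-empty finite graph $K$, possibly with isolated vertices, that meets $\partial F$ in one univalent end at the middle of each arc. We may suppose that $K$ is made of geodesic segments and is radial near $\partial F$.

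Take the union of $\{\pm e\}$ and of the four images of $K$ under $\mathcal G$. Make it connected by adding polygonal arcs in the interior of $F$, together with their images. We obtain a connected $\mathcal G$-invariant graph $B$ that coincides with $K$ near $\partial F$. Subdivide it invariantly so that $\pm e$ are vertices, $K$ is a subgraph, and no edge has both ends on $\partial F$. The edges with an end on $\partial F$ will be called \emph{legs}. They all belong to $K$.

Now thicken $B$ invariantly, using a small polygonal disc around each interior vertex and a thin band along each edge. The band along a leg is widened at its end so as to fit the corresponding black sector. Pinch every other band to a point at the middle of its edge. Colour black the discs, the bands and the sectors, and let $G$ be the boundary of this set. Its vertices are the points of $V$ and the pinch points, which have order two. At a pinch point, the positive smoothing restores the band and the negative smoothing cuts it. So, for every subgraph $K'\subset B$ containing all vertices and all legs, there is a smoothing of $G$ whose black set consists of the sectors and of a regular neighbourhood of $K'$.

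Since $B$ is connected, we can construct such a $K'$ from $K$ by repeatedly adding a new vertex, together with one edge that joins it to the previous graph. Each of these operations attaches a disc to the regular neighbourhood along a single boundary arc. This does not change its isotopy class relative to $\partial F$. The smoothing associated with $K'$ is therefore equivalent to $\Gamma$.
\end{proof}

Next we give an equation for $G$. Assign weight $3$ to $x$ and $y$ and weight $1$ to $t$, and put
\[ \delta_r(x,y,t)=(r^3x,r^3y,rt),\qquad \varrho=x^2+y^2+t^6,\qquad S=\{\varrho=1\}. \]
The function $w=z/t^3$ is a smooth chart of $S\cap\{t>0\}$ onto $\C$. It identifies $S\cap\{t\geq0\}$ with the closed disc $\overline{\C}$ obtained by adding to $\C$ its circle of directions at infinity. Once an integer $m$ is fixed, we associate with each $R\in\C[w]$ of degree at most $m$ the real polynomial
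\[ R^\sharp(x,y,t)=\re\big(t^{3m}R(z/t^3)\big). \]
It is weighted homogeneous of weight $3m$, it is annihilated by $\partial_x^2+\partial_y^2$, and $R^\sharp(-p)=(-1)^mR^\sharp(p)$. If $R$ has degree exactly $m\geq 1$, then $R^\sharp|_S$ has only ordinary zeros. Indeed, it equals $t^{3m}\re R(w)$ for $t\neq0$, and its restriction to the circle $t=0$ has $2m$ simple zeros.

The following is an equivariant form of the construction in \cite[Th.~1.1 and 1.3]{EJN}.

\begin{prop}\label{prop-polynomial}
There are a real polynomial $Q$, of even degree $m>0$, and a homeomorphism $S^2\to S$, commuting with the antipodal map, that carries $G$ onto the zero set of $Q^\sharp|_S$ and the black set onto $\{Q^\sharp>0\}$. No vertex is sent to the circle $t=0$. A vertex of order $k$ sent to $\{t>0\}$ becomes, in the chart $w$, a root of $Q$ of multiplicity $k$. This root is real if the vertex belongs to $V$.
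\end{prop}

\begin{proof}
The set $G\cap M$ is finite, for otherwise $\sigma$ would exchange the two sides of a segment of $G$, which have different colours. After a generic rotation around the $y$-axis, the equator $\{t=0\}$ is transverse to $G$ and avoids $G\cap M$ and all vertices. The equator and $M$ bound four open lunes, which $\mathcal G$ permutes simply transitively.

We first arrange that the equator crosses every edge of $G$. An edge that is not crossed meets one of the lunes. Draw an arc in that lune, transverse to $G$ and avoiding the vertices, from a point of the equator outside $G\cup M\cup\{\pm e\}$ to a point just beyond the edge. The four images of this arc are disjoint. Push thin fingers of the equator along all of them. This keeps the old crossings and creates crossings with the given edge. It is achieved by a $\mathcal G$-equivariant homeomorphism fixing $M$, whose inverse we apply to $G$. Finitely many steps suffice.

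Let $D=S^2\cap\{t\geq0\}$. Each component of $G\cap D$ is now a star, with $2k$ rays going from a centre to $\partial D$. For $k\geq2$ the centre is a vertex of $G$. For $k=1$ the component is an arc, and we choose the centres of these arcs $\sigma$-invariantly. The closure of a component of $D\setminus G$, which we call a face, is a disc. Its boundary consists alternately of arcs of $\partial D$ and of paths formed by two adjacent rays of a star.

We define a map $\pi\colon D\to\overline{\C}$. Orient $G$ as the boundary of the black set, and the imaginary axis as the boundary of the right half-plane. Map each ray homeomorphically onto a half of the imaginary axis, sending the centre to $0$ and respecting the orientations. Map each black arc of $\partial D$ onto the right half of the circle at infinity, and each white arc onto the left half. The boundary of each face is then a finite covering of the boundary of a half of $\overline{\C}$, and we extend $\pi$ to the face by coning. The reflection $\sigma$ preserves colours, reverses orientations and permutes the rays freely, and it acts as a reflection on each face that it preserves. So all choices can be made in such a way that $\pi\circ\sigma=\overline\pi$. The map $\pi$ is a branched covering of some degree $m>0$, with local degree $k$ at a centre with $2k$ rays.

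Pull back the complex structure by $\pi$. By the uniformization theorem, there is a homeomorphism $\psi$ from the interior of $D$ onto $\C$ such that $Q=\pi\circ\psi^{-1}$ is a polynomial of degree $m$. Under $\psi$, the map $\sigma$ becomes an antiholomorphic involution of $\C$, which after an affine change is the complex conjugation. Then $Q$ is real and $\psi$ maps $M\cap\{t>0\}$ onto the real axis. Over a neighbourhood of the circle at infinity, $\pi$ and $Q$ are unramified coverings, so $\psi$ extends to a homeomorphism $D\to\overline{\C}=S\cap\{t\geq0\}$. It carries $G\cap D$ onto the zero set of $Q^\sharp$ in this hemisphere, with the right colours.

Each of the two graphs meets the equator in $2m$ points, which the antipodal map shifts by $m$ places. Hence $\psi|_{\partial D}$ is isotopic, relative to these points, to a homeomorphism that commutes with the antipodal map. We perform this isotopy in a thin collar, in which the graph is a product, and extend $\psi$ to $S^2$ by antipodal symmetry. The colours agree on one hemisphere, hence everywhere. As the colouring of $G$ is antipodally invariant, $m$ is even.
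\end{proof}

From now on we identify $G$ with the zero set of $Q^\sharp|_S$, and we write $w_p$ for the coordinate of a point $p\in S\cap\{t>0\}$. Let $V^+=V\cap\{t>0\}$, let $k_v$ be the order of $v\in V^+$, and let $W$ be the set of the other vertices in $\{t>0\}$. Proposition \ref{prop-symmetric} provides signs $\epsilon(p),\epsilon(-p)\in\{\pm1\}$, for $p\in W$, such that the corresponding smoothing of $G$ is equivalent to $\Gamma$.

We now bring in the equation. The plane $\{y=0\}$ is non-characteristic for $L$. By the Cauchy--Kovalevskaya theorem, for each real polynomial $g$ there is a unique analytic germ $E(g)$ such that
\[ L\,E(g)=0\qquad\text{and}\qquad E(g)\equiv g \pmod{y^2}. \]
The operator $E$ is linear. If $L=\Delta$, then $E(g)=\sum_j g_j(x,t)\,y^j$ is a polynomial, because the recursion $(j+1)(j+2)\,g_{j+2}=-(\partial_x^2+\partial_t^2)g_j$ terminates.

\begin{lem}\label{lem-cauchy}
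Let $g$ be a real polynomial.
\begin{enumerate}
\item If $g$ is weighted homogeneous of weight $d$ and $(\partial_x^2+\partial_y^2)g=0$, then all monomials of $E(g)-g$ have weight greater than $d$.
\item If $g$ has order at least $k$ at a point $p$ of the plane $\{y=0\}$ close to $0$, then so has $E(g)$.
\end{enumerate}
\end{lem}

\begin{proof}
We use twice the following remark: a polynomial that is divisible by $y^2$ and is annihilated by an elliptic operator $\sum\alpha_{ij}\partial_i\partial_j$ with constant coefficients is zero. To see it, look at the lowest power of $y$.

(1) Since $a_{ij}(0)=\delta_{ij}$, we have $L=\partial_x^2+\partial_y^2+L'$, where $\partial_x^2+\partial_y^2$ lowers weights by $6$ and $L'$ lowers them by at most $5$. Put $h=E(g)-g$. Then $Lh=-L'g$ involves only weights $\geq d-5$. Suppose that the part $h_0$ of lowest weight of $h$ has weight $d'\leq d$. The terms of weight $d'-6$ give $(\partial_x^2+\partial_y^2)h_0=0$. As $y^2$ divides $h_0$, we get $h_0=0$, which is absurd.

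(2) Suppose that the leading form of $E(g)$ at $p$ has degree less than $k$. It is divisible by $y^2$, because $E(g)\equiv g\pmod{y^2}$, and it is annihilated by $\sum a_{ij}(p)\partial_i\partial_j$. So it vanishes, which is again absurd.
\end{proof}

Our solution will have the form
\begin{equation}\label{eq-solution}
u=E\big(Q^\sharp+t\,Q_1^\sharp+t^2Q_2^\sharp\big),\qquad\text{where}\qquad Q_j=R_j\prod_{v\in V^+}(w-w_v)^{k_v}.
\end{equation}
Here $R_1,R_2\in\C[w]$ have degree less than the cardinality of $W$, and are zero if $W$ is empty. By Proposition \ref{prop-polynomial}, the numbers $w_v$ and $w_p$ are distinct roots of $Q$, of multiplicities $k_v$ and $2$. Therefore $\deg Q_j\leq m$ and \eqref{eq-solution} makes sense. By Lagrange interpolation, the values $Q_j(w_p)$, for $p\in W$, can be prescribed at will.

For $r>0$, the map $\delta_r$ sends $S$ onto $\{\varrho=r^6\}$. Thus, for small $r>0$, the link of $u$ is the coloured zero set of
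\[ \varphi_r=r^{-3m}\,(u\circ\delta_r)|_S . \]
By Lemma \ref{lem-cauchy}(1), this family is analytic in $r$ around $0$ and $\varphi_0=Q^\sharp|_S$. More precisely, for $j=1,2$, the contribution of $Q_j$ to $\varphi_r$ is
\begin{equation}\label{eq-contribution}
r^j\,t^jQ_j^\sharp+O(r^{j+1}).
\end{equation}

Let us follow the vertices of $G$ along this deformation. Take first $v\in V^+$. The curve $\{z=w_vt^3\}$ is invariant under $\delta_r$ and passes through $v$ and $-v$. It lies in the plane $\{y=0\}$, because $w_v$ is real. Each of $Q^\sharp$, $Q_1^\sharp$ and $Q_2^\sharp$ is the real part of a polynomial divisible by $(z-w_vt^3)^{k_v}$. By Lemma \ref{lem-cauchy}(2), $u$ has order at least $k_v$ along this curve. Consequently, \emph{$\varphi_r$ has order at least $k_v$ at $\pm v$ for all small $r$, whatever $R_1$ and $R_2$ are.}

Take now $p\in W$. The points $\pm p$ are non-degenerate critical points of $\varphi_0$. They continue to critical points of $\varphi_r$, whose critical values $\gamma_{\pm p}(r)$ are analytic in $r$ and vanish at $r=0$. Since $\delta_r(-q)=\delta_{-r}(q)$ and $m$ is even, we have $\varphi_r(-q)=\varphi_{-r}(q)$. Hence
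\[ \gamma_p(r)=\alpha_pr+\beta_pr^2+O(r^3),\qquad \gamma_{-p}(r)=\gamma_p(-r)=-\alpha_pr+\beta_pr^2+O(r^3) \]
for some real numbers $\alpha_p,\beta_p$. Adding $r^j\chi+O(r^{j+1})$ to the family changes $\gamma_p(r)$ by $r^j\chi(p)+O(r^{j+1})$. So \eqref{eq-contribution} gives
\[ \alpha_p=t(p)^{3m+1}\re Q_1(w_p)+A_p,\qquad \beta_p=t(p)^{3m+2}\re Q_2(w_p)+B_p , \]
where $A_p$ does not depend on $Q_1$ and $Q_2$, and $B_p$ does not depend on $Q_2$. Choosing first $R_1$ and then $R_2$, we can therefore give arbitrary values to all the $\alpha_p$ and $\beta_p$. We take
\[ (\alpha_p,\beta_p)=\begin{cases}(\epsilon(p),0)&\text{if }\epsilon(-p)=-\epsilon(p),\\ (0,\epsilon(p))&\text{if }\epsilon(-p)=\epsilon(p).\end{cases} \]
Then \emph{$\gamma_{\pm p}(r)$ has the sign $\epsilon(\pm p)$ for all small $r>0$.}

\begin{lem}\label{lem-trivial}
With these choices, for small $r>0$, the coloured zero set of $\varphi_r$ is equivalent to the smoothing of $G$ given by the signs $\epsilon$.
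\end{lem}

\begin{proof}
By the Morse lemma with parameters, we can compose $\varphi_r$ with a smooth family of diffeomorphisms, supported near $W\cup(-W)$ and equal to the identity for $r=0$, in such a way that
\[ \varphi_r=x_1x_2+\gamma_p(r) \]
on a fixed coordinate disc around each $p\in W\cup(-W)$. Remove the interiors of these discs from $S$, and replace each point of $V$ by its circle of directions. The result is a compact surface with boundary. Near the circles corresponding to $\pm v$ we have $\varphi_r=s^{k_v}\widetilde\varphi_r$ in polar coordinates, where $\widetilde\varphi_r$ is smooth in all variables, including $r$.

Dividing $\varphi_r$ by a fixed function, equal to $s^{k_v}$ near these circles and positive elsewhere, we get a smooth family of functions on the whole surface. For $r=0$, zero is a regular value of the function and of its restriction to the boundary, since the zeros of $\varphi_0$ are ordinary. So, for small $r$, the zero sets are carried into one another by an isotopy of the surface, which preserves the colours. This isotopy descends when the circles are collapsed back to the points of $V$. In each removed disc, the zero set of $x_1x_2+\gamma_p(r)$ is the smoothing of sign $\epsilon(p)$.
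\end{proof}

Thus the solution \eqref{eq-solution} has link $\Gamma$, and it is a polynomial when $L=\Delta$. This proves Theorem \ref{theo-links}.

To obtain Theorem \ref{theo-main}, let $u\not\equiv0$ be a germ of solution at $(\R^3,0)$ with $u(0)=0$. It is ordinary by Lemma \ref{lem-leading}, so its link is balanced. Theorem \ref{theo-links} gives a harmonic polynomial with an equivalent link, and this polynomial is topologically equivalent to $u$ by Proposition \ref{prop-link}. \qed

\section{The higher dimensional case}\label{sec-higher}

The last argument used only that $u$ is ordinary. It shows that \emph{every ordinary germ is topologically equivalent to a harmonic polynomial}. The restriction of a solution to a three-dimensional slice need not solve an elliptic equation, but for suitable slices it is ordinary. This leads to the following result.

\begin{maintheorem}\label{theo-higher}
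Let $u\not\equiv0$ be a solution of \eqref{eq-L} on a connected open set $\Omega\subset\R^n$, $n\geq3$. There is a closed subanalytic set $Y\subset\Omega$ of dimension at most $n-4$ with the following property. For each zero $q\notin Y$ of $u$, there are a harmonic polynomial $P$ in three variables and a germ of homeomorphism $\Psi\colon(\R^3\times\R^{n-3},0)\to(\Omega,q)$ such that $u(\Psi(p,p'))$ and $P(p)$ have the same zeros and the same signs.
\end{maintheorem}

\begin{proof}
Take a subanalytic Whitney stratification of $\Omega$, with connected analytic strata, that is compatible with the analytic sets $\{\operatorname{ord}u\geq k\}$, $k\geq1$ (see \cite{DM}). Let $Y$ be the union of the strata of codimension at least four. Let $T$ be the stratum of $q$, of codimension $d\in\{1,2,3\}$, and let $N$ be an affine space of dimension $d$ transverse to $T$ at $q$. By Thom's first isotopy lemma \cite{Mather}, near $q$ the stratification is homeomorphic to the product of its trace on $N$ by $\R^{n-d}$. It is therefore enough to find a harmonic model for $f=u|_N$. For $d=1$ and $d=2$, Lemma \ref{lem-leading} and \eqref{eq-normal} provide the models $x$ and $\re z^k$.

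For $d=3$ we check that $f$ is ordinary. By Lemma \ref{lem-leading}, its leading form at $q$ is harmonic in suitable coordinates, so $f$ takes both signs. Near $q$, the set $N\setminus\{q\}$ meets only strata of codimension at most two, and it meets them transversally, by Whitney's condition (a). Let $p\neq q$ be a zero of $f$, lying on a stratum $T'$. Since $T_pN\to\R^n/T_pT'$ is onto, the leading form of $f$ at $p$ is the pull-back of the form $H$ of Lemma \ref{lem-leading}. If $T'$ has codimension one, then $p$ is a regular zero of $f$. If $T'$ has codimension two, then $N\cap T'$ is a curve and the leading form is a product of pairwise non-proportional real linear forms.
\end{proof}

By the maximum principle, a non-constant harmonic function has no local extrema. One may ask whether, conversely, every analytic function without local extrema is locally topologically equivalent to a harmonic one. The parity condition of Theorem \ref{theo-links} shows that this is false in all dimensions $n\geq3$.

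\begin{cor}
Regard $f=x^3-xy^2t$ as a function on $\R^n=\R^3\times\R^{n-3}$, $n\geq3$. It has no local extrema, but no germ of homeomorphism of $(\R^n,0)$ carries its zero set onto the nodal set of a solution of an equation \eqref{eq-L}.
\end{cor}

\begin{proof}
The critical points of $f$ lie in $\{x=0\}$. Since $f$ is odd in $x$ and is not identically zero, none of them is an extremum.

We say that a point of a closed set $Z\subset\R^n$ has \emph{type $k$} if, near this point, the pair $(\R^n,Z)$ is homeomorphic to the germ at the origin of $(\C,\{\re\zeta^k=0\})\times\R^{n-2}$. The complement of $Z$ then has $2k$ local components, so $k$ is well defined, and the nearby points of $Z$ have type $1$ or $k$. For $Z=\{f=0\}$, the points of $\{x=y=0,\ t>0\}$ have type $3$ and those of $\{x=t=0,\ y\neq0\}$ have type $2$. The points of $A=\{x=y=t=0\}$ are limits of both kinds, so they have no type. All other points of $Z$ have type $1$. In particular, at each point of $A$ the set of points of type $3$ has exactly one local component.

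Suppose that a germ of homeomorphism carries $Z$ onto the nodal set of a solution $u$. The image of $A$ has topological dimension $n-3$, so it contains a point $q$ outside the set $Y$ of Theorem \ref{theo-higher}. By this theorem and by Propositions \ref{prop-cone} and \ref{prop-link}, near $q$ the nodal set is, up to an ambient homeomorphism, the product of $\R^{n-3}$ by the cone over a balanced graph. As $q$ has no type, the same holds along the whole axis of this product. Hence the set of points of type $3$ has one local component at $q$ for each vertex of order $3$. The number of these vertices is even, which is a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BET} M.~Badger, M.~Engelstein and T.~Toro, \emph{Structure of sets which are well approximated by zero sets of harmonic polynomials}, Anal. PDE \textbf{10} (2017), 1455--1495.

\bibitem{Bar} C.~B\"ar, \emph{On nodal sets for Dirac and Laplace operators}, Comm. Math. Phys. \textbf{188} (1997), 709--721.

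\bibitem{BM} P.~B\'erard and D.~Meyer, \emph{In\'egalit\'es isop\'erim\'etriques et applications}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{15} (1982), 513--541.

\bibitem{Bers} L.~Bers, \emph{Local behavior of solutions of general linear elliptic equations}, Comm. Pure Appl. Math. \textbf{8} (1955), 473--496.

\bibitem{BPR} M.~Bilski, A.~Parusi\'nski and G.~Rond, \emph{Local topological algebraicity of analytic function germs}, J. Algebraic Geom. \textbf{26} (2017), 177--197.

\bibitem{Cheng} S.-Y.~Cheng, \emph{Eigenfunctions and nodal sets}, Comment. Math. Helv. \textbf{51} (1976), 43--55.

\bibitem{DM} L.~van den Dries and C.~Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. \textbf{84} (1996), 497--540.

\bibitem{EJN} A.~Eremenko, D.~Jakobson and N.~Nadirashvili, \emph{On nodal sets and nodal domains on $S^2$ and $\R^2$}, Ann. Inst. Fourier \textbf{57} (2007), 2345--2360.

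\bibitem{HS} R.~Hardt and L.~Simon, \emph{Nodal sets for solutions of elliptic equations}, J. Differential Geom. \textbf{30} (1989), 505--522.

\bibitem{Kuo} T.-C.~Kuo, \emph{On $C^0$-sufficiency of jets of potential functions}, Topology \textbf{8} (1969), 167--171.

\bibitem{Lewy} H.~Lewy, \emph{On the minimum number of domains in which the nodal lines of spherical harmonics divide the sphere}, Comm. Partial Differential Equations \textbf{2} (1977), 1233--1244.

\bibitem{LM} A.~Logunov and E.~Malinnikova, \emph{On ratios of harmonic functions}, Adv. Math. \textbf{274} (2015), 241--262.

\bibitem{Mather} J.~Mather, \emph{Notes on topological stability}, Bull. Amer. Math. Soc. \textbf{49} (2012), 475--506.

\bibitem{Milnor} J.~Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math. Studies 61, Princeton University Press, 1968.

\bibitem{Moise} E.~E.~Moise, \emph{Geometric topology in dimensions 2 and 3}, Graduate Texts in Mathematics 47, Springer, 1977.

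\bibitem{Mos} T.~Mostowski, \emph{Topological equivalence between analytic and algebraic sets}, Bull. Polish Acad. Sci. Math. \textbf{32} (1984), 393--400.

\end{thebibliography}

\end{document}
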